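\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\dmon}{d_{\mathsf{mon}}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\hits}{\mathsf{hits}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\cA}{\mathcal{A}}

\title{An Exact Algorithm and a Polynomial Pass Lower Bound\\ for Streaming Monotonicity Testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a boolean function on the vertices of an $n$-vertex DAG whose edges arrive in a stream. Azarmehr, Behnezhad, Chung, Ghafari, Lange and Rubinfeld showed how to $(1+\eps)$-approximate the distance of $f$ to monotonicity in $n^{1/2+o(1)}\poly(1/\eps)$ passes and $\Ot(n/\eps^2)$ space. Hoppenworth, Li, Mahabadi and Tarnawski have since lowered the exponent to $1/3$.

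We compute the distance \emph{exactly} in $O(\sqrt n\log^2 n)$ passes and $\Ot(n)$ space. As a special case we obtain exact bipartite matching within the same bounds, where the best known semi-streaming algorithm took $n^{2/3+o(1)}$ passes.

We also prove, unconditionally, that polynomially many passes are necessary. For every $\eps>0$ there is $\delta>0$ such that any constant-factor approximation in $n^\delta$ passes needs $n^{2-\eps}$ space. The same bound holds for $st$-reachability, for which the best semi-streaming lower bound was $\Omega(\log n/\log\log n)$ passes.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a directed acyclic graph (DAG) on $n$ vertices, labeled by $f:V\to\{0,1\}$. The labeling is \emph{monotone} if no edge leads from a $1$ to a $0$. Its \emph{distance to monotonicity} $\dmon(f)$ is the least number of labels whose flipping makes it monotone.

Azarmehr et al.~\cite{ABC26} introduced the problem of estimating $\dmon(f)$ when the edges are streamed and only $\Ot(n)$ bits of memory are available. Their main theorem is a $(1+\eps)$-approximation in $n^{1/2+o(1)}\poly(1/\eps)$ passes and $\Ot(n/\eps^2)$ space. It makes black-box use of single-source reachability, and the faster reachability algorithm of Hoppenworth et al.~\cite{HLMT26} brings it down to $n^{1/3+o(1)}\poly(1/\eps)$ passes. Neither bound is useful for exact computation, which calls for $\eps<1/n$.

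Our first result removes the approximation, and all dependence on $\eps$, from the theorem of \cite{ABC26}.

\begin{theorem}\label{thm:exact}
There is a randomized streaming algorithm that uses $O(\sqrt n\log^2 n)$ passes and $\Ot(n)$ space, and w.h.p.\ outputs $\dmon(f)$ together with a monotone function closest to $f$.
\end{theorem}

Only passes and space are charged. Between passes our algorithm uses exhaustive search, and we claim no polynomial bound on its running time.

Already on DAGs of depth one the exact problem contains bipartite matching. There the best semi-streaming bound was $n^{2/3+o(1)}$ passes \cite{HLMT26}, improving on $n^{3/4+o(1)}$ \cite{AJJST22}. A bound of $\Ot(\sqrt n)$ passes was known with $\Ot(n^{3/2})$ space \cite{BSW26}.

\begin{corollary}\label{cor:matching}
A maximum matching of a bipartite graph can be found w.h.p.\ in $O(\sqrt n\log^2n)$ passes and $\Ot(n)$ space.
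\end{corollary}

One would of course prefer polylogarithmically many passes. It is shown in \cite{ABC26} that a constant-factor approximation is at least as hard as $st$-reachability. But the pass complexity of reachability, a question going back to \cite{HRR98}, was only known to be $\Omega(\log n/\log\log n)$ \cite{GO16}. Our second result rules out even $n^{o(1)}$ passes.

\begin{theorem}\label{thm:lb}
For every $\eps>0$ there is $\delta>0$ such that the following hold for randomized streaming algorithms with success probability $2/3$.
\begin{enumerate}
\item[(a)] For large $n$, deciding $st$-reachability in $n$-vertex DAGs within $n^\delta$ passes requires $n^{2-\eps}$ bits of space.
\item[(b)] For $\alpha\ge1$ and large $n/\alpha$, an $\alpha$-approximation of $\dmon(f)$ within $(n/\alpha)^\delta$ passes requires $(n/\alpha)^{2-\eps}$ bits of space.
\end{enumerate}
\end{theorem}

Thus in $\Ot(n)$ space the pass complexity of distance to monotonicity is $n^{\Theta(1)}$ at every level of accuracy, from exact computation to an $n^{0.49}$-approximation.

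\subsection{Main Techniques: Random Margins and Self-Similar Graphs}

\paragraph{Following an ellipsoid.}
We do not use the violation graph of \cite{ABC26}. Instead we write $\dmon(f)$ as a linear program with $n+1$ variables and one constraint per edge. Among the ellipsoids inscribed in its feasible region, we track the one that maximizes log-volume minus $\theta$ times the objective. Multiplying $\theta$ by $1+\Ot(1/\sqrt n)$ barely moves this ellipsoid, so $\Ot(\sqrt n)$ steps reach the optimum. Inscribed ellipsoids go back to \cite{TKE88}, and an iteration count governed by the dimension is the theme of Lee and Sidford \cite{LS14}. The difficulty in a stream is that such methods keep a weight for every edge. In \cite{BSW26} these weights are recovered by storing all past steps, which is the reason for the $\Ot(n^{3/2})$ space.

\paragraph{Random margins.}
We require the ellipsoid to clear each constraint by a random margin with an exponential tail. Then every feasible ellipsoid that we can meet comes close to only $\Ot(n)$ constraints, because among many nearly tight constraints one would be violated. A single pass collects these constraints, and they determine the next ellipsoid. No history is kept. The argument is in the spirit of Clarkson's sampling lemma \cite{Cla95} and of exponential shifts \cite{MPX13}.

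\paragraph{Doubling the number of rounds.}
The lower bound starts from a recursive query problem. An instance has $D$ rows of $D$ smaller instances, and each row is guarded by two \emph{keys}, which are smaller instances too. Only one row has working keys. An algorithm may find that row and then read it, which doubles its number of rounds. Or it may read all rows at once, which multiplies its number of queries by $D$. We show that mixing these options does not help enough. A round-preserving lifting theorem \cite{CFKMP21} transfers the bound to communication.

\paragraph{Sharing vertices.}
With $r$ levels there are about $D^{2r}$ input bits, and they must fit on little more than $D^r$ vertices. So the rows must share vertices without creating false paths. We draw the graph in $\R^{d+2}$ and place each row near its own hyperplane, in such a way that edges of the other rows only cross this hyperplane in the harmless direction. Convexity has long been used for such purposes \cite{RS78,Hes03}. Placing selectors on both sides of overlapping gadgets is the basic step of \cite{AR20,CKPSSY21}, and the three-part recursion resembles Bennett's reversible simulation \cite{Ben89}. The new point is that all levels reuse the same dimensions at different scales. Each level then \emph{multiplies} the number of rounds by a constant, at a constant-factor cost in size.

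\subsection{Future Directions and Open Problems}

We do not determine the exponent. Our $\delta$ is very small, and we have not optimized it. For constant $\eps$, the $n^{1/3+o(1)}$ passes of \cite{HLMT26} remain the best known bound for a $(1+\eps)$-approximation. We do not know whether that many passes suffice for the exact distance.

\subsection{Further Related Work}

\paragraph{Multi-pass lower bounds.}
For $p$-pass reachability, Guruswami and Onak \cite{GO16} proved a space bound of $n^{1+\Omega(1/p)}/p^{O(1)}$. A bound of $n^{2-o(1)}$ was known for two passes \cite{AR20} and then for $o(\sqrt{\log n})$ passes \cite{CKPSSY21}. Theorem~\ref{thm:lb} extends it to $n^{o(1)}$ passes. Polynomial pass lower bounds were known for other problems, such as minimum cuts with very large capacities \cite{ACK19} and degeneracy \cite{AGLMM24}.

\paragraph{Linear programs in streams.}
Liu et al.~\cite{LSZZZ23} solve bipartite matching in $\Ot(\sqrt{|E|})$ passes and $\Ot(n)$ space, and general linear programs in $n$ variables in $\Ot(\sqrt n)$ passes and $\Ot(n^2)$ space. With unboundedly many rounds, two players can solve bipartite matching, and hence reachability, with $\Ot(n)$ bits \cite{BBEMN22}. So any proof of Theorem~\ref{thm:lb} by two-party communication has to exploit the bound on rounds.

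\section{Preliminaries}

\subsection{Definitions and Notation}

Edges and labels arrive in an arbitrary order, and space is measured in bits. We assume throughout that $n$ is sufficiently large. An $\alpha$-approximation of $x$ is a number in $[x/\alpha,x]$. The norm $\|\cdot\|$ is Euclidean. A \emph{query algorithm} works in rounds. In each round it reads a set of input coordinates, chosen according to its coins and the earlier answers.

\subsection{Standard Facts}

\begin{fact}[Sparsification \cite{BSS12}]\label{fact:bss}
Let $Q=\sum_i w_ia_ia_i^\top$ with $a_i\in\R^k$ and $w_i\ge0$, and let $0<\gamma<1$. There are weights $\tilde w_i\ge0$, of which $O(k/\gamma^2)$ are nonzero, with $(1-\gamma)Q\preceq\sum_i\tilde w_ia_ia_i^\top\preceq(1+\gamma)Q$.
\end{fact}

\begin{fact}[Limited independence \cite{BR94}]\label{fact:tail}
Let $t\ge4$ be even, and let $X$ be a sum of $t$-wise independent indicators with $\Ex X=\mu$. Then $\Pr[|X-\mu|\ge A]\le 8\big((t\mu+t^2)/A^2\big)^{t/2}$ for all $A>0$.
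\end{fact}

\begin{fact}[Determinants \cite{BCP83}]\label{fact:det}
The determinant of a $k\times k$ integer matrix with $O(\log k)$-bit entries can be computed in $O(\log^2k)$ work space, given read access to the entries.
\end{fact}

\begin{fact}[Lifting {\cite[Section 5]{CFKMP21}}, for the inner product gadget]\label{fact:lift}
There is a constant $c$ such that the following holds for $m\ge2$ and $b\ge c\log m$. Alice holds $\mathbf u_1,\dots,\mathbf u_m\in\{0,1\}^b$ and Bob holds $\mathbf v_1,\dots,\mathbf v_m\in\{0,1\}^b$. These \emph{encode} the string $X\in\{0,1\}^m$ with $X_i=\langle\mathbf u_i,\mathbf v_i\rangle\bmod2$. For every public-coin protocol with $T$ rounds and $C\le bm$ bits, there is a randomized query algorithm with $O(T)$ rounds and $O(C/b+1)$ queries whose output on each $X$ is within statistical distance $2^{-\Omega(b)}$ of the protocol's transcript on a uniformly random encoding of $X$.
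\end{fact}

\section{The Global Ellipsoid Path}\label{sec:global}

In this section we study the path that the algorithm follows, ignoring how the graph is accessed. Put $k=n+1$. We use variables $y=((x_v)_{v\in V},x_0)$ and the linear program
\[
\min\ c^\top y:=\sum_{v\in V}(1-2f(v))\,x_v+2n^2x_0
\quad\text{s.t.}\quad y\in[0,1]^k,\quad x_v-x_u+x_0\ge0\ \ \forall (u,v)\in E .
\]
Note that $\|c\|_1\le3n^2$. Write each constraint as $s_i(y)\ge0$, where $s_i$ is affine with gradient $a_i$. Then $1\le\|a_i\|\le\sqrt3$. Each constraint has a \emph{margin} $\xi_i$. The $2k$ box constraints have margin $4$. For now, the edge margins are arbitrary numbers in $[1,2]$.

\begin{definition}[Ellipsoids]
An \emph{ellipsoid} is a pair $p=(y,R)$ with $R$ symmetric positive definite. The \emph{load} of constraint $i$ at $p$ is $\xi_i\|Ra_i\|/s_i(y)$, or $\infty$ if $s_i(y)\le0$. For $J\subseteq E$, we call $p$ \emph{$J$-feasible} if all box constraints and all edges of $J$ have load at most $1$. The \emph{value} of $p$ is
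\[
V_\theta(p)=\ln\det R-\theta\,c^\top y .
\]
We call $p$ \emph{$\sigma$-optimal for $(J,\theta)$} if it is $J$-feasible and no $J$-feasible ellipsoid has value above $V_\theta(p)+\sigma$. \emph{Optimal} means $0$-optimal.
\end{definition}

The $J$-feasible ellipsoids form a convex set on which $V_\theta$ is concave. The box constraints force each column of $R$ to have norm at most $1/8$. Hence $\|R\|\le\sqrt k$, and $\det R\le8^{-k}$ by Hadamard's inequality.

The ellipsoid $p^0=(\frac12\mathbf 1,\frac18I)$ is $E$-feasible, since its edge loads are at most $\sqrt3/2$. It attains the bound on the determinant, so
\begin{equation}\label{eq:start}
p^0\text{ is $\sigma$-optimal for }(E,\ \sigma/(3n^2)).
\end{equation}
An optimal ellipsoid exists for every $(J,\theta)$ by compactness, because $V_\theta\to-\infty$ as $R$ becomes singular.

\subsection{Stability}

We first show that the optimum stays nearly optimal when $\theta$ grows a little. We then show that nearly optimal ellipsoids are close to each other.

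\begin{lemma}[Small steps]\label{lem:step}
Let $\eta>0$. If $p$ is optimal for $(E,\theta)$, then it is $(k\eta^2/2)$-optimal for $(E,(1+\eta)\theta)$.
\end{lemma}
\begin{proof}
Let $p'=(y',R')$ be $E$-feasible. Put $z=(\det R'/\det R)^{1/k}$ and $\Delta=c^\top(y'-y)$. By Minkowski's determinant inequality, for $\lambda\in[0,1]$,
\[
0\ge V_\theta((1-\lambda)p+\lambda p')-V_\theta(p)\ge k\ln(1+\lambda(z-1))-\lambda\theta\Delta .
\]
Letting $\lambda\to0$ gives $\theta\Delta\ge k(z-1)$. Therefore
\[
V_{(1+\eta)\theta}(p')-V_{(1+\eta)\theta}(p)\le k\big(\ln z-(1+\eta)(z-1)\big)\le k\big(\eta-\ln(1+\eta)\big)\le k\eta^2/2. \qedhere
\]
\end{proof}

\begin{lemma}[Stability]\label{lem:stable}
Let $\sigma$ be at most a small absolute constant, and let $p=(y,R)$ and $p'=(y',R')$ both be $\sigma$-optimal for $(J,\theta)$. Then for every $a\in\R^k$,
\[
\|R'a\|=(1\pm O(\sqrt\sigma))\|Ra\|\qquad\text{and}\qquad|a^\top(y'-y)|\le O(\sqrt\sigma)\|Ra\| .
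\]
Consequently, if a constraint (in $J$ or not) has load at most $1$ at $p$, then its loads at $p$ and $p'$ agree up to a factor $1\pm O(\sqrt\sigma)$.
\end{lemma}
\begin{proof}
Choose an invertible $A$ and a positive diagonal $\Sigma=\operatorname{diag}(\lambda_j)$ with $R^2=AA^\top$ and $R'^2=A\Sigma^2A^\top$. Let $h=A^{-1}(y'-y)/2$. Consider the two ellipsoids with center $\bar y=(y+y')/2$ and
\[
R_1^2=A\Big(\frac{I+\Sigma}2\Big)^2A^\top,\qquad R_2^2=A\Big(\Sigma+\frac{hh^\top}{16}\Big)A^\top .
\]
We check that both are $J$-feasible. Take a box constraint or an edge of $J$, with gradient $a$, margin $\xi\le4$, and slacks $s,s'$ at $y,y'$. With $g=A^\top a$ we have $\xi\|g\|\le s$, $\xi\|\Sigma g\|\le s'$ and $s'-s=2g^\top h$. The slack at $\bar y$ is $(s+s')/2$. The triangle inequality gives $\xi\|R_1a\|\le(s+s')/2$, and Cauchy--Schwarz gives
\[
\xi^2\|R_2a\|^2\le\xi^2\|g\|\,\|\Sigma g\|+(g^\top h)^2\le ss'+\Big(\frac{s'-s}2\Big)^2=\Big(\frac{s+s'}2\Big)^2 .
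\]

The values of the two ellipsoids exceed the average of $V_\theta(p)$ and $V_\theta(p')$ by
\[
\sum_j\ln\frac{1+\lambda_j}{2\sqrt{\lambda_j}}\qquad\text{and}\qquad\frac12\ln\Big(1+\frac{h^\top\Sigma^{-1}h}{16}\Big),
\]
respectively. So both quantities are at most $\sigma$. Every term of the first is nonnegative, which gives $\lambda_j=1\pm O(\sqrt\sigma)$. The second then gives $\|h\|=O(\sqrt\sigma)$. This proves the two estimates. The last claim follows because load at most $1$ implies $\|Ra_i\|\le s_i(y)$.
\end{proof}

\subsection{Rounding}

\begin{lemma}\label{lem:round}
Let $\theta\ge2k$. Suppose $p=(y,R)$ is $E$-feasible and $\frac14$-optimal for $(J,\theta)$. Then a monotone function closest to $f$ can be computed from $y$ and $f$ alone. Moreover, $f$ has the same distance to monotonicity in $(V,J)$ as in $G$.
\end{lemma}
\begin{proof}
For $g:V\to\{0,1\}$ let $c(g)=\sum_v(1-2f(v))g(v)$. The Hamming distance from $f$ to $g$ is $|f^{-1}(1)|+c(g)$. Let $\opt(J)$ be the minimum of $c(g)$ over the functions that are monotone on $(V,J)$. Then $\opt(J)\le\opt(E)\le0$.

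Let $g^*$ attain $\opt(J)$ and put $y^*=(g^*,0)$. The ellipsoid $((y+y^*)/2,R/2)$ is $J$-feasible. Hence $\theta(c^\top y-\opt(J))/2-k\ln2\le1/4$, and so
\[
c^\top y<\opt(J)+1\le1 .
\]
In particular $nx_0<1$, since otherwise $c^\top y\ge-n+2n$.

For $\tau\in(0,1]$ let $g_\tau(v)=1$ exactly when $x_v\ge\tau$. Call $\tau$ \emph{safe} if no $x_v$ lies in $[\tau-x_0,\tau)$. If $\tau$ is safe, the edge constraints show that $g_\tau$ is monotone on $G$. The unsafe thresholds have measure at most $nx_0<1$. Let $g$ minimize $c(g_\tau)$ over the safe thresholds; it suffices to try $\tau=1$ and the values $x_v$ and $x_v+x_0$. Every $\tau$ has $c(g_\tau)\ge-n\ge c(g)-2n$, so
\[
c^\top y=\int_0^1c(g_\tau)\,d\tau+2n^2x_0\ge c(g).
\]
Thus $\opt(E)\le c(g)<\opt(J)+1\le\opt(E)+1$. By integrality, $c(g)=\opt(E)=\opt(J)$.
\end{proof}

\section{Streaming Implementation}

In this section we prove Theorem~\ref{thm:exact}. With sufficiently large integer constants $C_1,C_2$, let
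\[
\Lambda=\lceil2\log_2n\rceil,\qquad\gamma=\frac1{2\Lambda},\qquad\sigma=\frac{\gamma^2}{C_1},\qquad\eta=\frac{\gamma}{C_1\lceil\sqrt k\rceil},\qquad K=C_2n\Lambda^3 .
\]
Hash the vertex pairs to $\Lambda$-bit strings by a random polynomial of degree less than $K$ over $\mathbb F_{2^\Lambda}$. This takes $\Ot(n)$ bits. The \emph{level} $\ell_e$ of an edge $e$ is the number of leading zeros of its hash. The levels are $K$-wise independent, and $\Pr[\ell_e\ge\ell]=2^{-\ell}$ for $0\le\ell\le\Lambda$. We use the margins
\[
\xi_e=(1+\gamma)^{\ell_e}\in[1,2].
\]
An edge is \emph{heavy} at $p$ if its load is at least $1/(1+\gamma)$.

\subsection{Storing an Ellipsoid}

Let $\nu=2^{-C_0\Lambda}$ for a large integer constant $C_0$. We call $(y,R)$ \emph{$J$-representable} if the coordinates of $y$ are multiples of $\nu$ in $[0,1]$ and $R^{-2}=\sum_iw_ia_ia_i^\top$, where the sum is over the box constraints and $J$, and the $w_i$ are multiples of $\nu$ in $[0,1/\nu]$. Such an ellipsoid takes $O((|J|+n)\log n)$ bits. Note that $p^0$ is $\emptyset$-representable.

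\begin{lemma}\label{lem:offline}
Given $J$ with $|J|\le K$ and $\theta\le4k$, one can find in $\Ot(n)$ space a $J$-representable ellipsoid that is $\sigma$-optimal for $(J,\theta)$. The load of any given edge at this ellipsoid can be compared with $1/(1+\gamma)$ in $\Ot(n)$ space.
\end{lemma}
\begin{proof}
Let $p=(y,R)$ be optimal for $(J,\theta)$. The ellipsoid $(1-n^{-5})p+n^{-5}p^0$ is $O(n^{-2})$-optimal, and its matrix has eigenvalues at least $n^{-5}/8$. By Lemma~\ref{lem:stable}, $R\succeq\Omega(n^{-5})I$. In particular the box constraints and the edges of $J$ have slack $\Omega(n^{-5})$ at $y$.

With $y$ fixed, $R^2$ maximizes $\ln\det$ under the linear constraints $a_i^\top R^2a_i\le s_i(y)^2/\xi_i^2$. The KKT conditions give $R^{-2}=\sum_iw_ia_ia_i^\top$ with $w_i\ge0$. Here $w_i\le\|R^{-2}\|=O(n^{10})$. Round $y$ to multiples of $\nu$, multiply the weights by $1+n^{-3}$, and round them up to multiples of $\nu$. For large $C_0$, the first rounding changes the slacks by a relative $o(n^{-3})$. The second changes $R^{-2}$ by a relative $o(n^{-3})$, because $R^{-2}\succeq I/k$. The result is therefore $J$-feasible, $J$-representable and $(1/n)$-optimal.

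Now enumerate all $J$-representable ellipsoids. By Cramer's rule, $\|Ra_i\|^2$ and $\det R^2$ are expressed by $O(1)$ determinants. After scaling these are $O(n\log n)$-bit integers, and Fact~\ref{fact:det} computes them from the stored weights. So in $\Ot(n)$ space we can compare loads exactly and evaluate $V_\theta$ to within $1/n$. The best feasible candidate is $(3/n)$-optimal, and $3/n\le\sigma$.
\end{proof}

\subsection{Counting Heavy Edges}

The next lemma holds for all ellipsoids at once. This matters because the ellipsoids we visit depend on the margins.

\begin{lemma}\label{lem:sparse}
With probability $1-2^{-\Omega(n)}$, every $E$-feasible, $E$-representable ellipsoid has at most $K$ heavy edges.
\end{lemma}
\begin{proof}
Let $p=(y,R)$ be such an ellipsoid. Apply Fact~\ref{fact:bss} to $R^{-2}$ with accuracy $\gamma/4$. The eigenvalues of $R^{-2}$ lie between $1/k$ and $\poly(n)$, so the new weights can be rounded to $O(\log n)$ bits. We obtain a \emph{sketch} of $p$: an ellipsoid with center $y$ whose loads are within a factor $1+\gamma$ of those of $p$. A sketch is described by $O(k\gamma^{-2}\log n)$ bits. Hence all sketches come from a family of size $2^{O(n\Lambda^3)}$ that does not depend on the margins. At the sketch of $p$, all loads are at most $1+\gamma$, and each edge that is heavy at $p$ has load at least $(1+\gamma)^{-2}$.

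Fix a member of the family whose center has positive slack on all edges. For each edge $e$, let $j_e\ge0$ be the least integer such that level $j_e$ would give $e$ load at least $(1+\gamma)^{-2}$. Level $j_e+4$ or more gives load above $1+\gamma$. Among the edges with $j_e\le\Lambda-4$, let $X$ count those with $\ell_e\ge j_e$, and let $Y$ count those with $\ell_e\ge j_e+4$. Then $\Ex Y=\Ex X/16$.

Apply Fact~\ref{fact:tail} with an even $t\approx K/1000$. If $\Ex X\le K/4$, then $\Pr[X\ge K/2]\le2^{-\Omega(K)}$. Otherwise $\Ex Y\ge K/64$, and $\Pr[Y=0]\le2^{-\Omega(K)}$. For large $C_2$, a union bound shows that with probability $1-2^{-\Omega(K)}$ no member of the family has both $X\ge K/2$ and $Y=0$.

The sketch of $p$ has $Y=0$, so it has $X<K/2$. Every heavy edge of $p$ that is not counted by $X$ has level at least $\Lambda-3$. The expected number of edges of such a level is at most $8n^22^{-\Lambda}\le8$. By Fact~\ref{fact:tail}, there are fewer than $K/2$ of them with probability $1-2^{-\Omega(K)}$.
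\end{proof}

\subsection{Proof of Theorem~\ref{thm:exact}}

\begin{center}
\fbox{\parbox{0.93\textwidth}{
\textbf{Algorithm 1:} \textsc{ExactDistance}
\begin{enumerate}
\item Store $f$ in one pass and draw the hash function. Set $p\gets p^0$ and $\theta\gets\sigma/(3n^2)$.
\item While $\theta<2k$:
\begin{enumerate}
\item In one pass, store the set $J$ of edges that are heavy at $p$. Abort if $|J|>K$.
\item Set $\theta\gets(1+\eta)\theta$.
\item Replace $p$ by a $J$-representable ellipsoid that is $\sigma$-optimal for $(J,\theta)$.
\end{enumerate}
\item Round the center of $p$ as in Lemma~\ref{lem:round}.
\end{enumerate}}}
\end{center}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We claim that $p$ is $\sigma$-optimal for $(E,\theta)$ whenever the loop condition is tested. Initially this is \eqref{eq:start}. Consider an iteration that replaces $(p,\theta)$ by $(p',\theta')$. Let $q$ be optimal for $(E,\theta)$ and let $q'$ be optimal for $(E,\theta')$.

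By Lemma~\ref{lem:step}, $q$ is $\sigma$-optimal for $(E,\theta')$. Apply Lemma~\ref{lem:stable} to $p,q$ and then to $q,q'$. It shows that the loads at $p$ and $q'$ agree up to a factor $1\pm O(\gamma/\sqrt{C_1})$. For large $C_1$, each edge outside $J$ therefore has load at most $1-\gamma/2$ at $q'$.

Removing constraints that are not tight preserves an optimum of a convex program. So $q'$ is optimal for $(J,\theta')$ as well. Now apply Lemma~\ref{lem:stable} to $q',p'$ and the set $J$. It shows that the edges outside $J$ have load at most $1$ at $p'$. Hence $p'$ is $E$-feasible, and $V_{\theta'}(p')\ge V_{\theta'}(q')-\sigma$. This proves the claim.

By the claim and Lemma~\ref{lem:sparse}, the algorithm aborts with probability $2^{-\Omega(n)}$. If it does not abort, its output is correct by Lemma~\ref{lem:round}. It makes $O(\eta^{-1}\log n)=O(\sqrt n\log^2n)$ passes. It stores $f$, the hash function, $\theta$, the set $J$ and $O(1)$ ellipsoids, so by Lemma~\ref{lem:offline} it uses $\Ot(n)$ space.
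\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:matching}]
Find a bipartition in one pass by maintaining a spanning forest. Label one side $1$ and the other $0$, and direct all edges from the first side to the second. Flipping a set of labels gives a monotone function exactly when the set is a vertex cover. By K\H{o}nig's theorem, $\dmon(f)$ is the maximum matching size, and this is true in every subgraph too. By Lemma~\ref{lem:round}, the last stored set $J$ thus contains a maximum matching of the input graph.
\end{proof}

\section{The Lower Bound}

In this section we prove Theorem~\ref{thm:lb}; the notation is independent of the previous two sections. Fix $0<\rho<1/20$ and $d=\lceil2/\rho\rceil$. Let $M$ be an integer with $10240\,dM\le M^{1+\rho}$, and put
\[
\Gamma=\Big\{\frac1{8M},\frac2{8M},\dots,\frac M{8M}\Big\}^d,\qquad D=|\Gamma|=M^d .
\]
All of these are constants, and $D^\rho\ge8$. The growing parameter is the number of levels.

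\subsection{The Query Problem}

\begin{definition}[Alive and dead inputs]
A level-$0$ input is one bit. It is \emph{alive} if it is $1$ and \emph{dead} if it is $0$. A level-$j$ input $X$ consists of $D^2+2D$ inputs of level $j-1$: the \emph{keys} $X_a^-,X_a^+$ and the \emph{cells} $X_{a,i}$, for $a,i\in\Gamma$. The cells with first index $a$ form \emph{row} $a$.
\begin{itemize}
\item $X$ is \emph{alive} if $X_a^-$, $X_{a,i}$ and $X_a^+$ are all alive for some $a$ and $i$.
\item $X$ is \emph{dead} if for some $a$, all cells of row $a$ are dead, and $X_{a'}^-$ and $X_{a'}^+$ are dead for all $a'\ne a$.
\end{itemize}
\end{definition}

We define a distribution $\mu_j$ on level-$j$ inputs, each equipped with a hidden set of \emph{critical} coordinates. Under $\mu_0$ the bit is $0$ and is critical. To sample from $\mu_j$:
\begin{enumerate}
\item Draw all keys and cells independently from $\mu_{j-1}$. Call the result the \emph{blank} input.
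\item Draw $a\in\Gamma$ uniformly. In each of $X_a^-$ and $X_a^+$, choose a uniformly random critical coordinate and flip it to $1$. Call these two coordinates the \emph{marks}.
\item Declare critical the critical coordinates of the cells in row $a$.
\end{enumerate}
By induction, a sample from $\mu_j$ is dead and has exactly $D^j$ critical coordinates. They all hold $0$, and flipping any one of them makes the input alive.

Fix \emph{prices} $\lambda_1,\dots,\lambda_T>0$. If a $T$-round query algorithm $\cA$ makes $q_t$ queries in round $t$, let $\cost(\cA)=\sum_t\lambda_tq_t$. Let $\hits(\cA)$ be the number of distinct critical coordinates that it reads. Define $\beta>0$ by $D^{-\beta}=1-\rho$.

\begin{lemma}\label{lem:prices}
If $\sum_{t=1}^T\lambda_t^{-\beta}\le(1+\rho)^j$, then on $\mu_j$ every randomized $T$-round algorithm satisfies
\[
\Ex\,\hits(\cA)\le8^j\,\Ex\,\cost(\cA).
\]
\end{lemma}
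\begin{proof}
For $j=0$ every price is at least $1$, and the claim is clear. Let $j\ge1$, and write $\omega=8^{j-1}$, $Q=D^j$ and $\bar c=\Ex\,\cost(\cA)$.

\paragraph{Capping the cost.}
Let $\cA'$ be $\cA$, halted just before a round that would take its cost above $Q/(4\omega)$. There are only $Q$ critical coordinates, so Markov's inequality gives
\begin{equation}\label{eq:cap}
\Ex\,\hits(\cA)\le\Ex\,\hits(\cA')+4\omega\bar c .
\end{equation}

\paragraph{The marks are rarely found early.}
Let $t_0\in\{0,\dots,T\}$ be largest with $\sum_{t\le t_0}\lambda_t^{-\beta}\le(1+\rho)^{j-1}$. Call the rounds $t\le t_0+1$ \emph{early}. Run $\cA'$ with the same coins on the actual input and on the blank input. Let $c_0$ be the cost of the early rounds of the blank run. Let $F$ be the event that the blank run reads a mark within its first $t_0$ rounds. The two runs make the same queries up to and including the first round in which a mark is read. So outside $F$ they make the same early queries.

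For each key, the first $t_0$ rounds of the blank run form a query algorithm on that key, which samples the rest of the input itself. The induction hypothesis applies to it. Given the blank run and the critical sets of the keys, each critical coordinate of a key is a mark with probability $1/Q$. Summing over the keys,
\begin{equation}\label{eq:found}
\Pr[F]\le\omega\,\Ex c_0/Q .
\end{equation}
We always have $c_0\le Q/(4\omega)$, and outside $F$ we have $c_0\le\cost(\cA)$. Thus $\Ex c_0\le\bar c+\Ex c_0/4$, that is, $\Ex c_0\le\frac43\bar c$.

\paragraph{Early queries to the right row are expensive.}
Let $\cA''$ be the actual run of $\cA'$, halted after the first round $t\le t_0$ in which it reads a mark, if there is one. For each $i\in\Gamma$, this defines a query algorithm on the cell $X_{a,i}\sim\mu_{j-1}$, which samples $a$, the marks and the rest of the input itself. We charge these algorithms new prices: $\lambda'_t=D\lambda_t$ in early rounds and $\lambda_t'=\lambda_t$ afterwards. If $t_0<T$, the choice of $t_0$ gives
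\[
\sum_t(\lambda_t')^{-\beta}=\sum_t\lambda_t^{-\beta}-\rho\sum_{t\le t_0+1}\lambda_t^{-\beta}\le(1+\rho)^j-\rho(1+\rho)^{j-1}=(1+\rho)^{j-1}.
\]
If $t_0=T$, the same bound is immediate. So the induction hypothesis applies.

Every early query of $\cA''$ is also made by the blank run, in the same round, and the blank run is independent of $a$. Hence the early queries of $\cA''$ to row $a$ have expected cost at most $\Ex c_0/D$ at the old prices, and at most $\Ex c_0$ at the new ones. Its later queries have expected cost at most $\bar c$. Summing over $i$ gives $\Ex\,\hits(\cA'')\le\omega(\Ex c_0+\bar c)$.

Finally, $\cA'$ and $\cA''$ agree outside $F$. By \eqref{eq:cap} and \eqref{eq:found},
\[
\Ex\,\hits(\cA)\le4\omega\bar c+\omega\,\Ex c_0+\omega(\Ex c_0+\bar c)\le\tfrac{23}3\,\omega\bar c\le8^j\bar c. \qedhere
\]
\end{proof}

\begin{corollary}\label{cor:query}
Suppose an algorithm makes at most $q$ queries in $T\le(1+\rho)^{\rho r}$ rounds. Suppose also that its acceptance probability on every alive level-$r$ input exceeds that on every dead one by at least $1/4$. Then $q\ge\frac14D^{(2-4\rho)r}$.
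\end{corollary}
\begin{proof}
Use the price $\lambda=D^{-(1-3\rho)r}$ in every round. We have
\[
(1-3\rho)\ln\frac1{1-\rho}\le\frac{(1-3\rho)\rho}{1-\rho}\le\frac{(1-\rho)\rho}{1+\rho}\le(1-\rho)\ln(1+\rho).
\]
So $\lambda^{-\beta}\le(1+\rho)^{(1-\rho)r}$, and Lemma~\ref{lem:prices} applies. Draw a dead input from $\mu_r$, and flip a uniformly random critical coordinate to get an alive one. The two runs differ only if the first reads the flipped coordinate. Therefore $1/4\le8^r\lambda q/D^r\le qD^{-(2-4\rho)r}$.
\end{proof}

\subsection{The Graph}

Given an encoding of a level-$j$ input $X$, as in Fact~\ref{fact:lift}, we build a graph $H(X)$ with a set of \emph{sources} and a set of \emph{sinks}. Its vertices are points $(t,x,z)\in\R\times\R^d\times\R$. The vertices, sources and sinks will not depend on the input. Put
\[
L=16d,\qquad B=40LM,\qquad\kappa=L/B=1/(40M),
\]
and define the linear maps
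\[
S(t,x,z)=\Big(\frac t{16},\frac x{16B},\frac z{16B^2}\Big),\qquad
\Phi_a(t,x,z)=\big(t,\ x+ta,\ z+2\langle a,x\rangle+t\|a\|^2\big)\quad(a\in\R^d).
\]
A direct calculation shows that $\Phi_a\Phi_{a'}=\Phi_{a+a'}$.

\paragraph{Level $0$.}
Let the bit be encoded by $\mathbf u,\mathbf v\in\{0,1\}^b$. Take vertices $(i,c)$ for $0\le i\le b$ and $(i,c,e)$ for $1\le i\le b$, where $c,e\in\{0,1\}$. Alice has the edges $(i-1,c)\to(i,c,\mathbf u(i))$. Bob has the edges $(i,c,e)\to(i,c\oplus e\,\mathbf v(i))$. The source $(0,0)$ reaches the sink $(b,1)$ exactly when the bit is $1$. There are $n_0=6b+2$ vertices. Place them, in a fixed topological order, at the points $(l/(2n_0),0,0)$ for $l=1,\dots,n_0$.

\paragraph{Level $j\ge1$.}
The graph $H(X)$ is the union of the copies
\[
S(H(X_a^\pm))+(\pm\tfrac14,a,0)\qquad\text{and}\qquad\Phi_a\big(S(H(X_{a,i}))+(0,i,0)\big)\qquad(a,i\in\Gamma),
\]
where coinciding points are identified. For all $a$ and $i$ we add fixed \emph{connector} edges. They go from every sink of the copy of $X_a^-$ to every source of the copy of $X_{a,i}$, and from every sink of the copy of $X_{a,i}$ to every source of the copy of $X_a^+$. The sources of $H(X)$ are those of the copies of the keys $X_a^-$. Its sinks are those of the copies of the keys $X_a^+$.

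By induction, if $X$ is alive then some source reaches some sink. The work lies in the dead case, since copies of different cells may overlap heavily. We first record the shape of the graph.

\begin{lemma}\label{lem:shape}
Let $X$ have level $j$, and let $T_j=2n_016^j$.
\begin{enumerate}
\item[(i)] All vertices of $H(X)$ lie in $[-\frac12,\frac12]^{1+d}\times[-d,d]$ and in $\frac1{T_j}\Z\times\frac1{T_jB^j}\Z^d\times\frac1{T_jB^{2j}}\Z$.
\item[(ii)] The displacement $(\tau,u,h)$ of each edge satisfies $\tau>0$, $\|u\|\le L\tau$ and $|h|\le L\tau$.
\end{enumerate}
In particular, $H(X)$ is a DAG with $O(b^{d+2})\,(16B)^{(d+2)j}$ vertices.
\end{lemma}
\begin{proof}
Both claims are clear at level $0$. Let $j\ge1$. The map $S$ sends the lattice of level $j-1$ to that of level $j$. The translations and the maps $\Phi_a$ preserve the latter lattice, because $4\mid T_j$ and $a,i\in\frac1B\Z^d$.

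Key vertices have $7/32\le|t|\le9/32$, and cell vertices have $|t|\le1/32$. As $\Gamma\subseteq(0,\frac18]^d$, all vertices have $\|x\|_\infty\le1/4$ and $|z|\le d$. This proves (i).

A connector has $\tau\ge3/16$, $\|u\|\le\sqrt d$ and $|h|\le2d$, so it satisfies (ii). By induction, an edge of level $j-1$ satisfies, after applying $S$,
\begin{equation}\label{eq:small}
\|u\|\le\kappa\tau\qquad\text{and}\qquad|h|\le\kappa^2\tau .
\end{equation}
After also applying $\Phi_a$, it has $\|u\|\le(\kappa+\|a\|)\tau$ and $|h|\le(\kappa+\|a\|)^2\tau$. Since $\kappa+\|a\|\le\sqrt d$, (ii) follows.
\end{proof}

Lipschitz constants on $\R^{1+d}$ refer to the norm $|t|+\|x\|$. A \emph{surface} is an $L$-Lipschitz function $\phi:\R^{1+d}\to\R$ that vanishes outside $(-1,1)^{1+d}$. A point $(t,x,z)$ is \emph{above} $\phi$ if $z\ge\phi(t,x)$, and \emph{below} it otherwise. A surface \emph{separates} $H(X)$ if all sources are above it, all sinks are below it, and no edge leads from above to below. In that case no source reaches a sink.

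\begin{lemma}\label{lem:dead}
If $X$ is dead, then some surface separates $H(X)$.
\end{lemma}
\begin{proof}
Let $\chi_0:\R^{1+d}\to[0,1]$ be $2$-Lipschitz, equal to $1$ on $[-\frac12,\frac12]^{1+d}$, and zero outside $(-1,1)^{1+d}$.

At level $0$, give the position of each vertex the value $-1/(2n_0)$ if it is reachable from the source, and $+1/(2n_0)$ otherwise. Interpolate linearly, and extend by constants, to get a $2$-Lipschitz function $g(t)$. Then $g\chi_0$ is a separating surface.

Now let $j\ge1$, and let $a$ witness that $X$ is dead.

\paragraph{Surfaces for the parts.}
The cells of row $a$ and the keys of the other rows are dead. Assign to each of them a separating surface, by induction. Assign to $X_a^-$ the surface $-2d\chi_0$, which has all vertices of $H(X_a^-)$ above it. Assign to $X_a^+$ the surface $2d\chi_0$, which has all vertices of $H(X_a^+)$ below it. The cells of the other rows get no surface.

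Shrink each assigned surface $\phi_Y$ to $\hat\phi_Y(t,x)=\phi_Y(16t,16Bx)/(16B^2)$. A point is above $\phi_Y$ exactly when its image under $S$ is above $\hat\phi_Y$. The function $\hat\phi_Y$ vanishes unless $|t|<1/16$ and $\|x\|_\infty<1/(16B)$. Along a displacement $(\tau,u)$ it changes by at most $\kappa^2|\tau|+\kappa\|u\|$. Define
\[
\psi(t,x)=\sum_{i\in\Gamma}\hat\phi_{X_{a,i}}(t,x-i),\qquad
\psi^\pm(t,x)=\sum_{a'\in\Gamma}\hat\phi_{X^\pm_{a'}}(t\mp\tfrac14,x-a').
\]
In each sum, at most one term is nonzero at any point. So each sum changes along $(\tau,u)$ by at most
\begin{equation}\label{eq:lip}
2\kappa^2|\tau|+2\kappa\|u\| .
\end{equation}

\paragraph{Gluing.}
Let $\chi:\R^{1+d}\to[0,1]$ be $8$-Lipschitz, equal to $1$ when $|t|\le1/16$ and $\|x\|_\infty\le1/2$, and zero when $|t|\ge3/16$ or $\|x\|_\infty\ge1$. Put $\pi(t,x)=2\langle a,x\rangle-t\|a\|^2$ and
\[
\phi(t,x)=\psi^-(t,x)+\psi^+(t,x)+\psi(t,x-ta)+\chi(t,x)\,\pi(t,x).
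\]
On $[-1,1]^{1+d}$ the function $\pi$ is $d$-Lipschitz and bounded by $d/2$. Hence $\chi\pi$ is $5d$-Lipschitz. By \eqref{eq:lip}, the other three terms together are $d$-Lipschitz. All four terms vanish outside $(-1,1)^{1+d}$, so $\phi$ is a surface.

At a vertex of a key, only that key's own term can be nonzero. At a vertex $(t,x,z)$ of any cell, $\psi^\pm=0$ and $\chi=1$. Therefore its height over $\phi$ is
\begin{equation}\label{eq:height}
z-\phi(t,x)=z'-\psi(t,x'),\qquad\text{where }(t,x',z')=\Phi_{-a}(t,x,z).
\end{equation}
It follows that in every key, and in every cell of row $a$, a vertex is above $\phi$ exactly when it was above the assigned surface. So no edge inside these copies leads from above to below. Moreover, the sources of $H(X)$ are above $\phi$ and its sinks are below.

\paragraph{Connectors.}
A connector into row $a$ ends at a source of a dead cell, which is above. A connector out of row $a$ starts at a sink of a dead cell, which is below. For $a'\ne a$, a connector into row $a'$ starts at a sink of the dead key $X_{a'}^-$, which is below. A connector out of row $a'$ ends at a source of the dead key $X_{a'}^+$, which is above. So no connector leads from above to below.

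\paragraph{Cells of the other rows.}
Take an edge inside a cell of row $a'\ne a$. Its displacement is $\Phi_{a'}(\tau,u,h)$, where $(\tau,u,h)$ satisfies \eqref{eq:small}. Let $w=a'-a$, so that $\|w\|\ge1/(8M)=5\kappa$. After applying $\Phi_{-a}$, the displacement becomes
\[
\Phi_w(\tau,u,h)=\big(\tau,\ u+\tau w,\ h+2\langle w,u\rangle+\tau\|w\|^2\big).
\]
By \eqref{eq:small}, \eqref{eq:lip} and \eqref{eq:height}, the height over $\phi$ grows along this edge by at least
\[
\tau\Big(\|w\|^2-2\kappa\|w\|-\kappa^2-2\kappa^2-2\kappa(\|w\|+\kappa)\Big)=\tau(\|w\|-5\kappa)(\|w\|+\kappa)\ge0 .
\]
Such an edge cannot lead from above to below either. Hence $\phi$ separates $H(X)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lb}}

\begin{proof}[Proof of part (a)]
We may assume $\eps\le1/2$. Take $\rho=\eps/12$. A level-$r$ input has $m=(D^2+2D)^r$ bits. Choose $b=\Theta(r)$ large enough for Fact~\ref{fact:lift}.

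To $H(X)$ add a vertex $s^*$ with edges to all sources, and a vertex $t^*$ with edges from all sinks. Give the fixed edges to Bob. To keep the two edge sets disjoint, redirect each of Alice's edges to a private copy of its head, and join that copy to the head by a fixed edge. Each player can build their own edges without communication. The graph is a DAG. In it, $s^*$ reaches $t^*$ if $X$ is alive, and by Lemma~\ref{lem:dead} it does not if $X$ is dead.

Our choice of $d$ and $M$ gives $(16B)^{d+2}\le M^{(1+\rho)(d+2)}\le D^{(1+\rho)^2}$. By Lemma~\ref{lem:shape}, for large $r$ the graph has at most $D^{(1+3\rho)r}$ vertices. Given $n$, take the largest $r$ with $D^{(1+3\rho)r}\le n$, and pad with isolated vertices. Let
\[
\delta=\frac{\rho\ln(1+\rho)}{4\ln D},
\]
so that $n^\delta\le(1+\rho)^{\rho r/2}\le D^{\rho r}$ for large $n$.

Suppose an algorithm decides reachability in $p\le n^\delta$ passes with at most $D^{(2-6\rho)r}$ bits of space. The players can simulate it by exchanging its memory. This gives a protocol with $2p$ rounds and $O(D^{(2-5\rho)r})\le bm$ bits, whose last message is the answer. Fact~\ref{fact:lift} turns the protocol into a query algorithm with $O(p)\le(1+\rho)^{\rho r}$ rounds and $O(D^{(2-5\rho)r})$ queries. That algorithm accepts alive inputs with probability at least $2/3-o(1)$, and dead inputs with probability at most $1/3+o(1)$. This contradicts Corollary~\ref{cor:query} for large $r$. The space therefore exceeds
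\[
D^{(2-6\rho)r}=\Omega\big(n^{(2-6\rho)/(1+3\rho)}\big),
\]
which is at least $n^{2-12\rho}=n^{2-\eps}$ for large $n$.
\end{proof}

\begin{proof}[Proof of part (b)]
We use the reduction of \cite{ABC26}. Take a reachability instance on $N=\lfloor n/(4\alpha)\rfloor$ vertices with terminals $s^*,t^*$, and label all its vertices $0$. Let $\ell=\lfloor(n-N)/2\rfloor$, so that $\ell>\alpha N$. Add $\ell$ vertices labeled $1$ with edges to $s^*$, and $\ell$ vertices labeled $0$ with edges from $t^*$. Add an isolated vertex if needed to reach $n$ vertices.

If $s^*$ reaches $t^*$, the new vertices form $\ell$ disjoint pairs in each of which a $1$ reaches a $0$. Then $\dmon(f)\ge\ell$. Otherwise, flipping the vertices reachable from $s^*$ makes $f$ monotone, and $\dmon(f)\le N$. An $\alpha$-approximation distinguishes these cases. Part (a), applied with $\eps/2$ and with $\delta$ then halved, completes the proof.
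\end{proof}

\end{document}
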